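# Generic regularity of nonlocal minimal surfaces in two extra dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that minimizers of the fractional $s$-perimeter are smooth for generic exterior data up to two dimensions above the critical one. In particular, they are generically smooth in $\mathbb R^4$ for every $s\in(0,1)$. For $s$ close to $1$ we obtain generic smoothness up to $\mathbb R^{10}$. The previous results reached $\mathbb R^3$ and $\mathbb R^8$. We also show that each side of every minimizing cone is foliated by smooth minimizers. The main tool is a superlinear separation estimate for nested minimizers at singular points.

## 1. Introduction

Let $n\ge2$, $s\in(0,1)$, $K(z)=|z|^{-n-s}$ and $L(A,B)=\int_A\int_BK(x-y)\,dy\,dx$. Following Caffarelli, Roquejoffre and Savin [CRS], a set $E\subset\mathbb R^n$ is a *minimizer* in a bounded Lipschitz domain $\Omega$ if it minimizes
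$$\operatorname{Per}_s(E;\Omega)=L(E\cap\Omega,E^c)+L(E\setminus\Omega,\Omega\setminus E)$$
among sets with the same *exterior datum* $E\setminus\Omega$. We write $\operatorname{Sing}E$ for the set of points of $\partial E\cap\Omega$ near which $\partial E$ is not smooth.

Let $n_s^*$ be the largest dimension in which all minimizing cones are half-spaces. Then $\operatorname{Sing}E$ is empty if $n\le n_s^*$, and has Hausdorff dimension at most $n-n_s^*-1$ otherwise [CRS].

### Previous results

One has $n_s^*\ge2$ for all $s$ (Savin–Valdinoci [SV]), $n_s^*\ge3$ for $s$ near $0$ (Tsiamis [T]), and $n_s^*\ge7$ for $s$ near $1$ (Caffarelli–Valdinoci [CV2]). Recent preprints give singular minimizing cones in $\mathbb R^8$ for $s$ near $1$ [NP, dPW] and in $\mathbb R^7$ for $s$ near $0$ [P].

For the classical Plateau problem, singularities can be perturbed away in $\mathbb R^8$ [HS], in $\mathbb R^9$ and $\mathbb R^{10}$ [CMS1, CMS2], and in $\mathbb R^{11}$ [CMSW].

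For the nonlocal problem, the best result I know of is due to Dipierro, Fernández-Real and Valdinoci [DFV]. They take $\Omega=B_1$ and a datum satisfying a Minkowski content condition. They find arbitrarily small perturbations whose minimizer is smooth if $n=n_s^*+1$, and has $\dim\operatorname{Sing}E\le n-n_s^*-2$ if $n\ge n_s^*+2$. This leaves generic smoothness open in dimension $n_s^*+2$.

### New results

Set $d\mu=(1+|y|)^{-n-s}dy$. Let $\mathcal X$ be the space of all measurable subsets of $\mathbb R^n\setminus\Omega$, modulo null sets, with the complete metric $\mu(G\triangle G')$.

Call a family $(G_t)_{t\in[0,1]}$ in $\mathcal X$ *increasing* if, for some $c>0$,
$$G_{t'}\subset G_t\quad\text{and}\quad\mu(G_t\setminus G_{t'})\ge c(t-t')\qquad\text{whenever }t'<t.$$
We say that a property of minimizers holds *generically* if both of the following are true:

* along every increasing family, for almost every $t$, all minimizers with datum $G_t$ have the property;
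* the data all of whose minimizers have the property contain a dense $G_\delta$ subset of $\mathcal X$.

**Theorem 1.** For every $n\ge 2$ and $s\in(0,1)$ there is $\gamma=\gamma(n,s)\in(0,1)$ such that:

1. if $n\le n_s^*+2$, then generically $\operatorname{Sing}E=\emptyset$;
2. if $n\ge n_s^*+3$, then generically $\dim\operatorname{Sing}E\le n-n_s^*-2-\gamma$.

Thus minimizers are generically smooth in $\mathbb R^4$ for all $s$ and, using [T], in $\mathbb R^5$ for small $s$. No regularity of the datum is required, and the perturbation can be confined to any ball outside $\Omega$.

For $s$ near $1$ we gain a further dimension. For $n\ge8$, let $\kappa_n$ be the smaller root of $\kappa(n-3-\kappa)=n-2$. Then $1<\kappa_n\le2$.

**Theorem 2.** Let $n\ge8$ and $1<\gamma<\kappa_n$. There is $s_0(n,\gamma)<1$ such that for $s\in(s_0,1)$:

1. if $n\le10$, then generically $\operatorname{Sing}E=\emptyset$;
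2. if $n\ge11$, then generically $\dim\operatorname{Sing}E\le n-9-\gamma$.

The next result is the nonlocal counterpart of the existence theorems of Hardt–Simon [HS] and Wang [W]. The works [NP, dPW, P] concern particular symmetric cones. Here the cone and its singular set are arbitrary.

**Theorem 3.** Let $s\in(0,1)$ and let $\mathcal C$ be any minimizing cone. There is an entire minimizer $F\supset\mathcal C$ with smooth boundary such that $x\cdot\nu_F>0$ on $\partial F$ and the dilates $\lambda\,\partial F$, $\lambda>0$, foliate $\mathbb R^n\setminus\overline{\mathcal C}$.

All three theorems use the following estimate.

**Theorem 4.** There are $C$ and $\gamma\in(0,1)$, depending only on $n$ and $s$, with the following property. Let $E\subset F$ be minimizers in $B_1$, let $0\in\partial E$, and put $d=\operatorname{dist}(0,\partial F)$. Then
$$\mu(F\setminus E)\le Cd,$$
and
$$\mu(F\setminus E)\le Cd^{1+\gamma}\qquad\text{if }0\in\operatorname{Sing}E.$$

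We do not reach $\mathbb R^{11}$ in Theorem 2, and we do not claim uniqueness in Theorem 3.

### Method

The strategy is that of Fernández-Real and Yu [FY] for the Alt–Caffarelli problem, which builds on [CMS1, W]. The distance between nested minimizers behaves like a positive Jacobi field, and a singularity forces it to grow by a definite factor at each smaller scale. The key idea of [FY] is that a non-sharp gain, obtained by compactness without any Simons identity, already gives one more dimension.

We implement this idea directly at the nonlinear level. We deform one minimizer into the other by a map that is conformal at a contact point. Because $s<1$, this changes the kernel by an integrable amount. The device is related to Caffarelli's sup-convolutions with variable radius [Ca].

## 2. Preliminaries

Sets are identified up to null sets. We put $\overline E=\{x:|E\cap B_r(x)|>0\text{ for all }r>0\}$ and $\partial E=\overline E\cap\overline{E^c}$. An *entire* minimizer is a minimizer in every ball. A *minimizing cone* is a dilation-invariant entire minimizer other than $\emptyset$ and $\mathbb R^n$. Complements of minimizers are minimizers. Write
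$$\tilde\chi_E=\chi_{E^c}-\chi_E,\qquad H_E(x)=\mathrm{p.v.}\int\tilde\chi_E(y)K(y-x)\,dy.$$

We use the following known facts, for fixed $s$.

**(P1) Compactness** [CRS]. Minimizers in $B_{R_k}$, with $R_k\to\infty$, subconverge in $L^1_{\rm loc}$ to an entire minimizer. When minimizers converge in $L^1_{\rm loc}(\mathbb R^n)$, their boundaries converge locally in Hausdorff distance inside the domain. Limits of singular points are singular.

**(P2) Regularity** [CRS, BFV]. If a minimizer has a tangent ball on one side at a boundary point $x$ inside the domain, then its boundary is smooth near $x$. At such regular points $H_E=0$.

**(P3) Monotonicity** [CRS]. For $x\in\partial E$ there is a density $\Theta_E(x,r)$, nondecreasing in $r$ and invariant under translation, scaling and complementation. It is continuous under convergence of minimizers in $B_{R_k}$, $R_k\to\infty$. For entire $E$, it is constant in $r$ exactly when $E-x$ is a cone. Every blow-up of $E$ at $x$ is a minimizing cone of density $\Theta_E(x,0^+)$. If $\mathcal C'\times\mathbb R^j$ is a minimizing cone, so is $\mathcal C'$.

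**(P4) Comparison** (see [DFV]). Minimizers $E,F$ in $\Omega$ with $E\setminus\Omega\subset F\setminus\Omega$ are nested, and $E\subset F$ if their data differ. Indeed, replacing $E,F$ by $E\cap F,E\cup F$ lowers the sum of the energies by $2L(E\setminus F,F\setminus E)$.

**(P5) Strict maximum principle** (Dipierro–Savin–Valdinoci [DSV, Theorem 1.1]). If $E\subset F$ are minimizers in $B_r(x)$ and $x\in\partial E\cap\partial F$, then $E=F$.

**(P6) Varying the datum.** If $G_k\to G$ in $\mathcal X$, then minimizers with data $G_k$ subconverge to a minimizer with datum $G$. Indeed, as functionals of $E\cap\Omega$, the energies differ by at most $L(\Omega,G_k\triangle G)$. This tends to $0$ because $L(\Omega,\Omega^c)<\infty$. The claim follows from the compact embedding $W^{s,1}(\Omega)\subset L^1(\Omega)$ and Fatou's lemma.

### Conformal deformations

A matrix is *conformal* if it equals $aQ$ with $a>0$ and $Q\in SO(n)$. If $1\le|N|\le2$ and $|g|\le\frac12$, there is a conformal matrix $T$ with
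$$T^{\mathsf T}N=N+g,\qquad T=I+\frac{Ng^{\mathsf T}-gN^{\mathsf T}+(g\cdot N)I}{|N|^2}+O(|g|^2).\tag{2.1}$$
To see this, take $a=|N+g|/|N|$, and let $Q^{\mathsf T}$ be the rotation in the plane of $N$ and $g$ that takes the direction of $N$ to that of $N+g$.

**Lemma 2.1.** Let $x_0\in\partial E$ and $y_0\in\partial F$ be regular points of minimizers. Let $\Phi=\mathrm{id}+X$, where $X\in C_c^\infty(\mathbb R^n;\mathbb R^n)$ and $\|DX\|_\infty\le\frac12$. Assume that $\Phi(x_0)=y_0$, that $D\Phi(x_0)=aQ$ is conformal, and that $\Phi(E)\subset F$ near $y_0$. Put
$$R(z)=K(\Phi(x_0+z)-y_0)\det D\Phi(x_0+z)-a^{-s}K(z).$$
Then $|R(z)|\le C(n)\|X\|_{C^2}\min(|z|,1)K(z)$, and
$$2\int_{F\setminus\Phi(E)}K(y-y_0)\,dy-2\int_{\Phi(E)\setminus F}K(y-y_0)\,dy=\int\tilde\chi_E(x_0+z)R(z)\,dz.\tag{2.2}$$

*Proof.* For $|z|\le1$, the bound follows from Taylor's formula and the identity $K(aQz)a^n=a^{-s}K(z)$. For $|z|\ge1$, both terms of $R$ equal $(1+O(\|DX\|_\infty))K(z)$. In particular $R$ is integrable.

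The left side of (2.2) is $H_{\Phi(E)}(y_0)-H_F(y_0)=H_{\Phi(E)}(y_0)$. Substitute $y=\Phi(x_0+z)$ in this principal value. The sets $\Phi^{-1}(B_{ar}(y_0))$ and $B_r(x_0)$ differ by a set of measure $O(r^{n+1})$, on which the kernel is $O(r^{-n-s})$. Since $s<1$, the two truncations have the same limit. Hence
$$H_{\Phi(E)}(y_0)=a^{-s}H_E(x_0)+\int\tilde\chi_E(x_0+z)R(z)\,dz,$$
and $H_E(x_0)=0$. ∎

For a pair $E\subset F$ we write
$$\delta(x)=\operatorname{dist}(x,\overline{F^c}).$$
This function is $1$-Lipschitz, and equals $\operatorname{dist}(x,\partial F)$ on $\overline E$. If $E\ne F$ are minimizers in $B_1$, then $\delta>0$ on $\overline E\cap B_1$ by (P5).

## 3. Superlinear separation

In this section constants depend only on $n$ and $s$, unless indicated otherwise.

**Lemma 3.1.** There are $\theta\in(0,\frac14)$ and $C$ with the following property. Let $E\subset F$ be minimizers in $B_1$, with $0\in\overline E$ and $0<h:=\delta(0)\le\theta^2$. Suppose that, for some $|p|\le1$,
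$$\delta(x)\ge h(1+p\cdot x-|x|^2)\qquad\text{on }\overline E\cap B_1.\tag{3.1}$$
Then

(a) $\mu(F\setminus E)\le Ch$;

(b) $\operatorname{Sing}E\cap B_\theta=\emptyset$.

*Proof.* **Step 1: the contact points are regular.** Choose $y_0=he\in\partial F$ with $|e|=1$. The ball $B_h\subset F$ is tangent to $\partial F$ at $y_0$.

The function $|x-y_0|-h(1+p\cdot x-|x|^2)$ is smooth near $0$ and nonnegative on $\overline E\cap B_1$. It vanishes at $0$, where its gradient is $-e-hp\ne0$. So $0\in\partial E$, and $E$ has an exterior tangent ball there. By (P2), both points are regular.

**Step 2: the deformation.** By (2.1) there is a conformal $T$ with $T^{\mathsf T}e=e+hp$ and $\|T-I\|\le C_1h$. Put $\Lambda=C_1^2+2$ and
$$X_0(x)=he+(T-I)x-\Lambda h|x|^2e.$$
Then $X_0\cdot e=h(1+p\cdot x-\Lambda|x|^2)$, and the component of $X_0$ orthogonal to $e$ has length at most $C_1h|x|$.

Fix a dimensional $\rho\in(0,1)$ such that $X_0\cdot e\ge h/2$ in $B_\rho$. On $\overline E\cap B_\rho\setminus\{0\}$,
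$$|X_0|\le X_0\cdot e+C_1^2h|x|^2=h(1+p\cdot x-2|x|^2)<\delta(x).$$

Let $X=\zeta X_0$, where $0\le\zeta\le1$ is a fixed cutoff supported in $B_\rho$ and equal to $1$ near $0$. Then $\|X\|_{C^2}\le Ch$. The map $\Phi=\mathrm{id}+X$ satisfies $\Phi(E)\subset F$, $\Phi(0)=y_0$ and $D\Phi(0)=T$. For small $\theta$, Lemma 2.1 gives
$$\int_{F\setminus\Phi(E)}K(y-y_0)\,dy\le Ch.\tag{3.2}$$
Hence $\mu(F\setminus\Phi(E))\le Ch$. A change of variables gives $|\mu(\Phi(E))-\mu(E)|\le Ch$. Together these prove (a).

Pulling (3.2) back by the bi-Lipschitz map $\Phi$, we also obtain
$$|(\Phi^{-1}(F)\setminus E)\cap B_r|\le Chr^{n+s}\qquad\text{for all }r>0.\tag{3.3}$$

**Step 3: proof of (b).** Suppose that (b) fails along a sequence of pairs with $\theta\to0$. We omit the index, and rotate so that $e$ is fixed. By (P1), the sets $E'=E/\theta$ subconverge to an entire minimizer $E_\infty$ that has a singular point.

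Fix a unit vector $f$ with $\alpha:=f\cdot e>0$, and fix $M>1$. For $x\in\overline E\cap B_{2M\theta}$ we have $X(x-\alpha hf)=he+O(hM\theta)$. Since $|e-\alpha f|^2=1-\alpha^2$, it follows that
$$|\Phi(x-\alpha hf)-x|\le h\big(\sqrt{1-\alpha^2}+CM\theta\big)<\delta(x)$$
for small $\theta$, where the last inequality uses (3.1). Thus $(E-\alpha hf)\cap B_{M\theta}\subset\Phi^{-1}(F)$.

Put $\tau=\alpha h/\theta$, which tends to $0$. Rescaling (3.3) gives
$$|((E'-\tau f)\setminus E')\cap B_M|\le C(M,\alpha)\,\tau\,\theta^{1+s}.$$
Given $0<\sigma<M$, let $j=\lfloor\sigma/\tau\rfloor$. Adding $j$ translates of this estimate gives
$$|((E'-j\tau f)\setminus E')\cap B_{M-\sigma}|\le C(M,\alpha)\,\sigma\,\theta^{1+s}\longrightarrow0.$$

Since $M,\sigma,f$ are arbitrary, $E_\infty-v\subset E_\infty$ whenever $v\cdot e>0$. By continuity the same holds when $v\cdot e\ge0$. So $\chi_{E_\infty}$ is a monotone function of $x\cdot e$ alone. Such a set has no singular point, a contradiction. ∎

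**Proof of Theorem 4.** Since $\mu$ is finite, we may assume $d\le\theta^2/8$. We may also assume $E\neq F$. Put
$$m(r)=\min_{\overline E\cap\overline B_r}\delta.$$
For $4d/\theta^2\le r\le\frac12$, consider
$$t=\min_{x\in\overline E\cap B_r}\frac{\delta(x)}{(1-|x|^2/r^2)^2}\le d.$$
The minimum is attained at some $x_0$, because $m(r)>0$.

Let $u=1-|x_0|^2/r^2$ and $\ell=ru/4$. Then $B_\ell(x_0)\subset B_r$. The inequality $(1+v)^2\ge1+2v$ gives
$$\delta(x_0+\ell x)\ge\delta(x_0)\Big(1-\frac{x_0}{r}\cdot x-\frac u8|x|^2\Big)\qquad\text{if }|x|<1,\ x_0+\ell x\in\overline E.$$
Moreover $h:=\delta(x_0)/\ell=4tu/r\le\theta^2$. So Lemma 3.1 applies to $(E-x_0)/\ell$ and $(F-x_0)/\ell$.

First take $r=\frac12$. Since $\ell+|y-x_0|\le1+|y|$, part (a) gives
$$\mu(F\setminus E)\le\int_{F\setminus E}\frac{dy}{(\ell+|y-x_0|)^{n+s}}\le Ch\ell^{-s}\le Ctu^{1-s}\le Ct.$$
As $m(\frac14)\ge\frac9{16}t$, we obtain
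$$\mu(F\setminus E)\le C\,m(\tfrac14)\le Cd.\tag{3.4}$$

Now assume $0\in\operatorname{Sing}E$, and let $r$ be any radius in the range above. Part (b) gives $|x_0|\ge\theta\ell$. If $u\ge\frac12$, this implies $|x_0|\ge\theta r/8$. If $u<\frac12$, the same bound is immediate. With $\lambda=\theta/16$ we therefore have $u\le1-4\lambda^2$, and
$$m(\lambda r)\ge t(1-\lambda^2)^2=\delta(x_0)\frac{(1-\lambda^2)^2}{u^2}\ge\Big(\frac{1-\lambda^2}{1-4\lambda^2}\Big)^2m(r)\ge\lambda^{-\gamma}m(r)$$
for some $\gamma=\gamma(n,s)\in(0,1)$.

Let $r_k=\lambda^k/4$, and take the first $k\ge0$ with $r_k<4d/\theta^2$. Iterating,
$$d\ge m(r_k)\ge(4r_k)^{-\gamma}m(\tfrac14)\ge c\,d^{-\gamma}m(\tfrac14).$$
Together with (3.4), this proves the theorem. ∎

## 4. A better exponent for $s$ near $1$

**Theorem 4.1.** Let $n\ge8$ and $0<\gamma<\kappa_n$. There is $s_0(n,\gamma)<1$ such that the following holds for $s\in(s_0,1)$. If $E$ is a minimizer in $B_1$ and $0\in\operatorname{Sing}E$, then there is $C=C(E,s,\gamma)$ such that
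$$\mu(F\setminus E)\le C\operatorname{dist}(0,\partial F)^{1+\gamma}$$
for every minimizer $F\supset E$ in $B_1$.

We use three further known facts. Here "area-minimizing" refers to the classical perimeter.

**(C1)** Let $s_k\to1$, and let $E_k$ be $s_k$-minimizers in $B_{R_k}$, with $R_k\to\infty$. A subsequence converges in $L^1_{\rm loc}$ to an entire area-minimizing set [ADM]. The boundaries converge locally in Hausdorff distance [CV1]. Near each regular point of the limit they are eventually smooth graphs, converging in $C^1$. This last statement follows from the improvement of flatness, and the resulting $C^{1,\alpha}$ estimate, which are uniform as $s\to1$ ([CV2, Theorem 1 and its proof]; see also [FFMMM, §3]).

**(C2)** The regular part of an entire area-minimizing boundary is dense and connected [BG], and its singular set has dimension at most $n-8$. Two nested entire area-minimizing sets with a common boundary point coincide [S1].

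**(C3)** Let $\Sigma\subset S^{n-1}$ be the regular part of the link of a singular area-minimizing cone. Then
$$\sup_{0\ne f\in C_c^\infty(\Sigma)}\frac{\int_\Sigma(|A_\Sigma|^2f^2-|\nabla f|^2)}{\int_\Sigma f^2}\ge n-2.$$
This is Zhu's extension [Z] of Simons' eigenvalue estimate.

### 4.1 The limiting inequality

Let $s_k\to1$. Let $E_k\subset F_k$ be $s_k$-minimizers in $B_{R_k}$, $R_k\to\infty$, both converging to an area-minimizing cone $\mathcal C$. Let $\delta_k$ be the associated distance functions.

Let $M$ be the regular part of $\partial\mathcal C$, with Jacobi operator $J=\Delta_M+|A_M|^2$. Given positive numbers $t_k\to0$, define the lower relaxed limit $w:M\to[0,\infty]$ by
$$w(x)=\inf\Big\{\liminf_j\frac{\delta_{k_j}(x_j)}{t_{k_j}}:\ k_j\to\infty,\ x_j\in\partial E_{k_j},\ x_j\to x\Big\}.$$
It is lower semicontinuous.

**Lemma 4.2.** If a smooth function $\psi$ touches $w$ from below at $\bar x\in M$, then $J\psi(\bar x)\le0$.

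*Proof.* **Step 1: graphs.** Choose coordinates in which $\bar x=0$ and the outer normal there is $e_n$. In a small cylinder, $\mathcal C,E_k,F_k$ are the subgraphs of functions $u,u_k,v_k$ on $\overline{B'_{2\rho}}\subset\mathbb R^{n-1}$. Here $\nabla u(0)=0$, and $u_k,v_k\to u$ in $C^1$. We take $\rho$ so small that $\psi\le w$ on this piece of $M$.

With $\nu_n=(1+|\nabla u|^2)^{-1/2}$, the $C^1$ convergence gives
$$\delta_k(x',u_k(x'))=(1+o(1))\,\nu_n(x')\,(v_k-u_k)(x')\tag{4.1}$$
uniformly on $\overline{B'_\rho}$.

Since $J\nu_n=0$ and $\nabla\nu_n(0)=0$, we have $J\psi(0)=\Delta_{x'}(\psi/\nu_n)(0)$. It therefore suffices to prove $\Delta\varphi(0)\le0$ for
$$\varphi=\psi/\nu_n-\beta|x'|^2,$$
where $\beta>0$ is arbitrary. Fix $\varepsilon>0$ such that $\varepsilon|\nabla u(x')|^2\le\beta|x'|^2$ on $\overline{B'_\rho}$. Constants below may depend on these choices, but not on $k$. We write $t=t_k$ and $s=s_k$.

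**Step 2: doubling of variables.** Let $c_k$ be the minimum of
$$\Psi_k(x',y')=\frac{v_k(y')-u_k(x')}{t}+\frac{|y'-x'|^2}{2\varepsilon t^2}-\varphi(x')$$
on $\overline{B'_\rho}\times\overline{B'_{2\rho}}$. Let it be attained at $(x_k',y_k')$, and write $y_k'=x_k'+\varepsilon tq_k$.

Comparison with $\Psi_k(x_k',x_k')$ gives $|q_k|\le2\operatorname{Lip}v_k$. So $y_k'$ is an interior point for large $k$, and $q_k=-\nabla v_k(y_k')$. It follows that
$$c_k=\frac{(v_k-u_k)(x_k')}{t}-\varphi(x_k')-\frac\varepsilon2|\nabla u(x_k')|^2+o(1).$$

Pass to a subsequence that realizes the relaxed limit $w(0)=\varphi(0)$. Along it, $\limsup c_k\le0$. If $x_k'\to x_\infty'$ along a further subsequence, then (4.1) and $\psi\le w$ give $\liminf c_k\ge\frac\beta2|x_\infty'|^2$. Hence $x_k'\to0$, $c_k\to0$ and $q_k\to0$.

**Step 3: the deformation.** Put
$$x_k=(x_k',u_k(x_k')),\quad y_k=(y_k',v_k(y_k')),\quad N=(q_k,1),\quad g=(\nabla\varphi(x_k'),0).$$
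Let $T$ be the conformal matrix from (2.1) with $T^{\mathsf T}N=N+tg$. Define $Y=(Y',Y_n)$ by
$$Y'(x)=\varepsilon q_k+t^{-1}\big((T-I)(x-x_k)\big)',\qquad Y_n(x)=c_k+\varphi(x')-\frac{|Y'(x)|^2}{2\varepsilon}.$$
These fields are bounded in $C^3$ near $0$, uniformly in $k$. Let $\Phi=\mathrm{id}+t\zeta Y$, where $\zeta$ is a fixed cutoff with small support that equals $1$ near $0$. We check the hypotheses of Lemma 2.1.

* The equality $\Psi_k(x_k',y_k')=c_k$ gives $\Phi(x_k)=y_k$.
* The matrices $tDY(x_k)$ and $T-I$ have the same first $n-1$ rows. Multiplying either on the left by $N^{\mathsf T}$ gives $tg^{\mathsf T}$. So they are equal, and $D\Phi(x_k)=T$.
* The inequality $\Psi_k(x',x'+tY'(x))\ge c_k$ gives $\Phi(E_k\cap\{\zeta=1\})\subset F_k$.

The set $\Phi(E_k)\setminus F_k$ therefore stays a fixed distance from $y_k$. It is contained in $\Phi(E_k)\setminus E_k$, which has measure $O(t)$ because the $u_k$ are uniformly Lipschitz. So (2.2) yields
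$$\frac{1-s}{t}\int\tilde\chi_{E_k}(x_k+z)R(z)\,dz\ge-C(1-s).\tag{4.2}$$

**Step 4: the limit of (4.2).** The quadratic term in the Taylor expansion of $Y$ at $x_k$ is $P_k(z)e_n$, for a quadratic form $P_k$. By (2.1), $t^{-1}((T-I)z)'\to-z_n\nabla\varphi(0)$. Hence
$$P_k(z)\longrightarrow P(z)=\tfrac12D^2\varphi(0)[z',z']-\frac{|\nabla\varphi(0)|^2}{2\varepsilon}z_n^2.$$

Fix a small $r>0$. For $|z|<r$, write $\Phi(x_k+z)-y_k=T(z+tW(z))$. Then $W=P_ke_n+O(|z|^3+t|z|^2)$, with the corresponding bound for first derivatives. Since $T=aQ$ with $a=1+O(t)$,
$$\begin{aligned}R(z)&=a^{-s}\big[K(z+tW)\det(I+tDW)-K(z)\big]\\&=t\,\partial_n(KP_k)(z)+O\big(t|z|^{2-n-s}+t^2|z|^{1-n-s}\big).\end{aligned}$$
The error terms contribute $O(1-s)+O(t)$ to the left side of (4.2). By Lemma 2.1, the region $|z|\ge r$ contributes $O_r(1-s)$.

For large $k$ and $|z|<r$, we have $\tilde\chi_{E_k}(x_k+z)=\operatorname{sign}z_n$ outside a set $\{|z_n|\le\sigma_r|z'|\}$, where $\sigma_r\to0$ as $r\to0$. The function $\partial_n(KP_k)$ is homogeneous of degree $1-n-s$, and $(1-s)\int_0^r\varrho^{-s}d\varrho\to1$. Letting $k\to\infty$ and then $r\to0$ in (4.2), we obtain
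$$0\le\mathcal I:=\int_{S^{n-1}}\operatorname{sign}(z_n)\,\partial_n\big(|z|^{-n-1}P\big).$$

Apply the divergence theorem to $|z|^{-n-1}Pe_n$ on the upper and lower halves of an annulus. This field is homogeneous of degree $1-n$, so the spherical boundary terms cancel. What remains is
$$\mathcal I=-2\int_{S^{n-2}}P(z',0)=-\frac{|S^{n-2}|}{n-1}\Delta\varphi(0).$$
Thus $\Delta\varphi(0)\le0$. ∎

### 4.2 Growth toward the vertex

The next lemma is a viscosity version of the Jacobi field estimates in [S2, W].

**Lemma 4.3.** Suppose $\mathcal C$ is singular and $w\not\equiv0$. Let $0<\gamma'<\kappa_n$, and let $A\subset M\cap B_1$ be compact. Then there is $c>0$ such that
$$w(\vartheta x)\ge c\,\vartheta^{-\gamma'}\qquad\text{for }x\in A,\ 0<\vartheta\le1.$$

*Proof.* By Lemma 4.2, $\min(w,1)$ is superharmonic in the viscosity sense. Since $M$ is connected, $w>0$ everywhere.

Put $\omega_0=\gamma'(n-3-\gamma')<n-2$. By (C3), we can choose a connected smooth domain $D\Subset\Sigma$, containing the radial projection of $A$, whose positive Dirichlet eigenfunction $\phi$ satisfies
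$$(\Delta_\Sigma+|A_\Sigma|^2)\phi=\omega\phi,\qquad\omega>\omega_0.$$
If $\Sigma$ is compact, take $D=\Sigma$.

For $0<\rho<1$, let $f(r)=r^{-\gamma'}\big(1-(\rho/r)^{n-3-2\gamma'}\big)$. In polar coordinates on $(\rho,1)\times D$,
$$J(f\phi)=(\omega-\omega_0)\,r^{-2}f\phi>0.$$

The ratio $w/(f\phi)$ is positive and lower semicontinuous on $(\rho,1]\times D$. It tends to $+\infty$ as $r\to\rho$ and at $\partial D$. If its infimum is finite, it is attained, and Lemma 4.2 shows that this happens at $r=1$. So in every case
$$\frac{w}{f\phi}\ge\frac{\min_{\overline D}\min(w,1)}{\max\phi}>0.$$
This bound does not depend on $\rho$. Let $\rho\to0$. ∎

### 4.3 Iteration

There is $b=b(n)\in(0,\frac18)$ such that every area-minimizing cone has a boundary point $z$ with $|z|=\frac12$ and no singular point in $B_{3b}(z)$. This follows from the compactness of these cones, the density of regular points, and the fact that limits of singular points are singular.

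For a pair $E\subset F$ with $0\in\partial E$, define
$$a(r)=\sup_{z\in\partial E\cap\overline B_r}\ \inf_{\partial E\cap B_{br}(z)}\delta.$$

**Lemma 4.4.** Given $0<\gamma<\kappa_n$, there is $\eta\in(0,\frac18)$ with the following property. Let $s>1-\eta$, and let $E\subsetneq F$ be minimizers in $B_{1/\eta}$. Assume that $0\in\operatorname{Sing}E$, that $\delta(0)\le\eta$, and that $|(E\triangle Z)\cap B_{1/\eta}|\le\eta$ for some dilation-invariant set $Z$. Then
$$a(\vartheta)\ge\vartheta^{-\gamma}a(1)\qquad\text{for some }\vartheta\in[\eta,\tfrac12].$$

*Proof.* Take counterexamples with $\eta=1/k$. By (C1), $E_k$ subconverges to a singular area-minimizing cone $\mathcal C$. Any limit of $F_k$ contains $\mathcal C$ and has $0$ on its boundary, so it equals $\mathcal C$ by (C2). Hence $t_k:=a_k(1)\to0$. Also $t_k>0$ by (P5).

Choose $z_k\in\partial E_k\cap\overline B_1$ with $\delta_k\ge t_k/2$ on $\partial E_k\cap B_b(z_k)$. Pass to a subsequence with $z_k\to z_\infty$, and define $w$ along it. Then $w\ge\frac12$ on the nonempty set $M\cap B_b(z_\infty)$.

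Let $z$ be the point associated with $\mathcal C$ in the definition of $b$, and put $A=\partial\mathcal C\cap\overline B_{2b}(z)$. Lemma 4.3, applied with $\gamma'\in(\gamma,\kappa_n)$, gives $\vartheta\in(0,\frac12]$ such that $w\ge2\vartheta^{-\gamma}$ on $\vartheta A$.

Choose $\hat z_k\in\partial E_k$ with $\hat z_k\to\vartheta z$. By the definition of $w$, for large $k$,
$$\delta_k\ge\vartheta^{-\gamma}t_k\qquad\text{on }\partial E_k\cap B_{b\vartheta}(\hat z_k).$$
Thus $a_k(\vartheta)\ge\vartheta^{-\gamma}a_k(1)$. This is a contradiction once $1/k<\vartheta$. ∎

**Proof of Theorem 4.1.** Let $s_0=1-\eta$ and fix $s>s_0$. By (P1) and (P3), there is $r_0=r_0(E)\le\eta$ such that, for every $r\le r_0$, the set $E/r$ satisfies the closeness condition of Lemma 4.4 for some cone $Z$.

Let $F\supsetneq E$ and $d=\delta(0)$, which we may assume finite. As long as $d\le\eta r_j$, the rescaled lemma gives $r_{j+1}\le r_j/2$ with
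$$r_{j+1}^\gamma a(r_{j+1})\ge r_j^\gamma a(r_j).$$
Stop at the first $k\ge0$ with $r_k<d/\eta$. Since $a(r)\le d+r$,
$$r_0^\gamma a(r_0)\le r_k^\gamma(d+r_k)\le2(d/\eta)^{1+\gamma}.$$
Finally, for small $d$, (3.4) gives $\mu(F\setminus E)\le C\,m(\frac14)\le C\,a(r_0)$. For $d$ bounded below, the theorem is trivial. ∎

## 5. Generic regularity

We may assume $m_*:=n-n_s^*-1\ge0$. The dimension reduction and slicing below follow the scheme of [FRS, CMS2, DFV]. We give the proofs because we need them for arbitrary nested families.

**Lemma 5.1.** If $\mathcal C$ is a singular minimizing cone and $\mathcal C\subset\mathcal C+y$, then $\mathcal C=\mathcal C+y$.

*Proof.* By scaling, $\mathcal C\subset\mathcal C+y/N$ for every integer $N\geq1$. The set $(\mathcal C+y)\setminus\mathcal C$ is a union of $N$ translates of $(\mathcal C+y/N)\setminus\mathcal C$, by vectors of length at most $|y|$. Theorem 4 gives
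$$\mu((\mathcal C+y)\setminus\mathcal C)\le C_y\,N\cdot N^{-1-\gamma}\longrightarrow0.\qquad∎$$

**Proposition 5.2.** Let $\mathcal E$ be a family of minimizers in $\Omega$ that is totally ordered by inclusion. Then $S=\bigcup_{E\in\mathcal E}\operatorname{Sing}E$ has Hausdorff dimension at most $m_*$.

*Proof.* By (P5), each $x\in S$ lies on the boundary of exactly one $E_x\in\mathcal E$. Put $\Theta(x)=\Theta_{E_x}(x,0^+)$.

*Claim.* For $x\in S$ and $\varepsilon>0$ there is $\eta>0$ such that, for every $r<\eta$, the set
$$\{y\in S\cap B_r(x):\Theta(y)>\Theta(x)-\eta\}$$
lies within distance $\varepsilon r$ of an affine plane of dimension at most $m_*$.

Suppose this fails for $\eta=1/k$ and radii $r_k<1/k$. Along a subsequence, $(E_x-x)/r_k$ converges to a singular cone $\mathcal C$. The set $V=\{v:\mathcal C+v=\mathcal C\}$ is a linear subspace, and $\dim V\le m_*$ by (P3).

After passing to a further subsequence, we find $y_k\in S$ with
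$$\Theta(y_k)>\Theta(x)-1/k,\qquad(y_k-x)/r_k\to y\notin V,$$
such that $(E_{y_k}-x)/r_k$ converges to an entire minimizer $F$. Then $y\in\partial F$, and $F$ and $\mathcal C$ are nested. Taking complements if necessary, assume $\mathcal C\subset F$. By (P3),
$$\Theta_F(y,\rho)\ge\Theta(x)=\Theta_{\mathcal C}(0,1)\qquad\text{for all }\rho>0.$$

Every limit of $(F-y)/\rho$ as $\rho\to\infty$ contains $\mathcal C$ and has $0$ on its boundary. By (P5) it equals $\mathcal C$. So $\Theta_F(y,\rho)\to\Theta(x)$ as $\rho\to\infty$, and monotonicity forces $\Theta_F(y,\cdot)$ to be constant. Thus $F-y$ is a cone, and $F-y=\mathcal C$. Lemma 5.1 now gives $y\in V$. This contradiction proves the claim.

Fix $\beta>m_*$ and a small $\varepsilon>0$. Split $S$ into countably many pieces $S'$, on each of which, for some integer $j$, we have $\eta(x)>1/j$ and $\operatorname{osc}\Theta<1/j$. For $x\in S'$ and $r<1/j$, the claim lets us cover $S'\cap B_r(x)$ by $C(n)\varepsilon^{-m_*}$ balls of radius $\varepsilon r$ centred in $S'$. Choose $\varepsilon$ with $C(n)\varepsilon^{\beta-m_*}<1$ and iterate. This gives $\mathcal H^\beta(S')=0$. ∎

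**Proof of Theorems 1 and 2.** Let $\gamma$ be an exponent for which the conclusion of Theorem 4 or Theorem 4.1 holds. We show that, generically,
$$\begin{cases}\operatorname{Sing}E=\emptyset&\text{if }m_*<1+\gamma,\\ \dim\operatorname{Sing}E\le m_*-1-\gamma&\text{if }m_*\ge1+\gamma.\end{cases}\tag{5.1}$$
With the exponent of Theorem 4, this is Theorem 1. For Theorem 2, use Theorem 4.1 with $\gamma>1$, and increase $s_0$ so that $n_s^*\ge7$. Then $m_*\le n-8$.

*Almost every parameter.* Let $(G_t)$ be an increasing family, and let $\mathcal E$ consist of all minimizers for all the data $G_t$. By (P4), $\mathcal E$ is totally ordered. Let $S$ and $E_x$ be as in Proposition 5.2, and let $\tau(x)$ be the parameter of the datum of $E_x$.

For $x,y\in S$, apply the separation estimate in a ball around $x$, to the sets or to their complements. Translating and rescaling changes $\mu$ by a bounded factor. We get
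$$|\tau(x)-\tau(y)|\le c^{-1}\mu(E_x\triangle E_y)\le C_x|x-y|^{1+\gamma},$$
with $C_x$ independent of $y$.

Let $S_j=\{x\in S:C_x\le j\}$, and fix $\beta>m_*$. Given $\varepsilon>0$, cover $S_j$ by subsets $U_i$ of diameters $d_i$ with $\sum d_i^\beta<\varepsilon$. Each $\tau(U_i)$ lies in an interval $I_i$ of length at most $jd_i^{1+\gamma}$.

If $m_*<1+\gamma$, take $\beta=1+\gamma$. It follows that $\tau(S_j)$ is a null set.

Otherwise, the Hausdorff content of a fibre satisfies
$$\mathcal H_\infty^{\beta-1-\gamma}(S_j\cap\tau^{-1}(t))\le\sum_id_i^{\beta-1-\gamma}\chi_{I_i}(t).$$
The right side has integral at most $j\varepsilon$. So the left side vanishes for almost every $t$. Taking the union over $j$, and letting $\beta\downarrow m_*$ along a sequence, proves (5.1) for almost every $t$.

*Density.* Let $G\in\mathcal X$, and let $B$ be any ball outside $\Omega$. After passing to complements if necessary, $|B\setminus G|>0$. Choose nested sets $A_t\subset B\setminus G$ with $\mu(A_t)=t\mu(B\setminus G)$. The family $G\cup A_t$ is increasing. So (5.1) holds for all minimizers of data arbitrarily close to $G$ that differ from $G$ only in $B$.

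*The $G_\delta$ property.* Fix a compact set $A\subset\Omega$ and numbers $\beta,\varepsilon>0$. If minimizers $E_k$ converge to $E$, then by (P1) the set $\operatorname{Sing}E_k\cap A$ eventually lies in any given neighbourhood of $\operatorname{Sing}E\cap A$. By (P6), each of the following conditions therefore defines an open subset of $\mathcal X$:

* all minimizers satisfy $\operatorname{Sing}E\cap A=\emptyset$;
* all minimizers satisfy $\mathcal H_\infty^\beta(\operatorname{Sing}E\cap A)<\varepsilon$.

The set of data for which all minimizers satisfy (5.1) is a countable intersection of such sets. ∎

## 6. The foliation

**Proof of Theorem 3.**

**Step 1: star-shaped approximations.** Let $G_\varepsilon=\{\operatorname{dist}(\cdot,\overline{\mathcal C})<\varepsilon\}$, and let $F_\varepsilon$ be a minimizer in $B_1$ that equals $G_\varepsilon$ outside $B_1$.

For $|v|<\varepsilon$, the exterior datum of $\mathcal C+v$ is strictly contained in that of $F_\varepsilon$. By (P4), $\mathcal C+v\subset F_\varepsilon$. Hence $G_\varepsilon\subset F_\varepsilon$.

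For $\lambda>1$, the set $\lambda F_\varepsilon$ is a minimizer in $B_1$ and contains $\lambda G_\varepsilon=G_{\lambda\varepsilon}$. Its exterior datum therefore strictly contains that of $F_\varepsilon$. By (P4) again, $F_\varepsilon\subset\lambda F_\varepsilon$.

**Step 2: an entire limit.** Since $|\partial\mathcal C|=0$, (P6) shows that any limit $F_0$ of $F_\varepsilon$ as $\varepsilon\to0$ is a minimizer in $B_1$ with the same datum as $\mathcal C$. It has the same energy as $\mathcal C$, so it is also a minimizer in $B_2$. It contains $\mathcal C$ and shares boundary points with it in $B_2\setminus\overline B_1$. By (P5), $F_0=\mathcal C$.

Consequently $d_\varepsilon=\operatorname{dist}(0,\partial F_\varepsilon)$, which is positive, tends to $0$. A subsequence of $F_\varepsilon/d_\varepsilon$ converges to an entire minimizer $F$ with
$$\mathcal C\cup B_1\subset F,\qquad\operatorname{dist}(0,\partial F)=1,\qquad F\subset\lambda F\quad(\lambda>1).$$

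**Step 3: smoothness and transversality.** Let $\lambda=2^{1/N}$. The set $2F\setminus F$ has positive measure, and it is the union of the sets $\lambda^j(\lambda F\setminus F)$ for $0\le j<N$. Therefore
$$\mu(\lambda F\setminus F)\ge\frac{2^{-n}}{N}\mu(2F\setminus F)\ge c(\lambda-1).\tag{6.1}$$

Let $p\in\partial F$. Then $\operatorname{dist}(p,\lambda\,\partial F)\le(\lambda-1)|p|$. If $p$ were singular, Theorem 4 would give $\mu(\lambda F\setminus F)\le C_p(\lambda-1)^{1+\gamma}$. This contradicts (6.1) as $N\to\infty$. So $\partial F$ is smooth.

The linear estimate of Theorem 4, together with (6.1), now gives
$$c_p(\lambda-1)\le\operatorname{dist}(p,\lambda\,\partial F)=(\lambda-1)|p\cdot\nu_F(p)|+o(\lambda-1).$$
Hence $p\cdot\nu_F(p)\ne0$. It is positive because $F\subset\lambda F$.

**Step 4: the leaves fill one side.** By (P5), the hypersurfaces $\lambda\,\partial F$, $\lambda>0$, are pairwise disjoint and do not meet $\overline{\mathcal C}$.

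As $\lambda\to0$, every limit of $\lambda F$ contains $\mathcal C$ and has $0$ on its boundary, so it equals $\mathcal C$. Thus a point $x\notin\overline{\mathcal C}$ lies outside $\overline{\lambda F}$ for small $\lambda$. It lies in the interior of $\lambda F$ for large $\lambda$. So it lies on some $\lambda\,\partial F$.

The map $(\lambda,p)\mapsto\lambda p$ is therefore a bijection from $(0,\infty)\times\partial F$ onto $\mathbb R^n\setminus\overline{\mathcal C}$. By Step 3, it is a diffeomorphism. ∎
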